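# The exact size of the subvector Anderson–Rubin and Cragg–Donald tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** In linear instrumental-variables models, the robust subvector Anderson–Rubin statistic, the continuously updated overidentification statistic and the Cragg–Donald rank statistic are all squared distances to a set of low-rank matrices. We find the least favorable null distribution of this distance when neither identification strength nor covariance is restricted. It is either the projection bound $\chi^2_N$ or the mixture $\frac12\chi^2_{N-1}+\frac12\chi^2_N$, and the Radon–Hurwitz number decides which. For independent heteroskedastic data we prove a smaller bound. We also show that the conventional test is invalid there, with size that can approach one. Finally, we give a uniformly valid wild bootstrap that attains these improvements automatically and loses nothing under strong identification.

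## 1. The problem and previous results

Fix integers $k\ge p>r\ge1$ and put
$$q=p-r,\qquad N=kq,\qquad d=(k-r)q .$$
Let $V$ be the set of real $k\times p$ matrices of rank at most $r$. We observe a Gaussian matrix $X$ with mean $M$ and positive definite covariance $\Sigma=\operatorname{Var}(\operatorname{vec}X)$. We test $M\in V$ using
$$J(X)=\min_{Y\in V}\|X-Y\|_\Sigma^2,\qquad \|Y\|_\Sigma^2=(\operatorname{vec}Y)'\Sigma^{-1}\operatorname{vec}Y .$$
This is the statistic of Cragg and Donald (1997). Section 6 treats non-Gaussian data and estimated $\Sigma$.

When $r=p-1$, write $m=p-1$. Then
$$J=\min_{a\ne0}\,(Xa)'\operatorname{Var}(Xa)^{-1}(Xa).$$
Consider the model $y=Y\beta+W\gamma+\varepsilon$, with $k$ instruments $\mathbf Z$ and $m$ nuisance coefficients $\gamma$. For $X=n^{-1/2}\mathbf Z'(y-Y\beta_0,W)$, $J$ is the robust subvector Anderson–Rubin statistic for $\beta=\beta_0$. If $Y$ is absent, it is the continuously updated overidentification statistic.

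Under strong identification $J$ is asymptotically $\chi^2_d$, which gives the *conventional* critical value. The question is which critical value is needed without an identification assumption. The best previous results are as follows.

* **Projection.** $J$ is always stochastically smaller than $\chi^2_N$ (see Stock and Wright 2000; Dufour and Taamouti 2005). I. Andrews and Mikusheva (2016a) improve projection bounds for null manifolds of bounded curvature. The curvature of $V$ is unbounded.
* **Kronecker covariance**, as under homoskedasticity. The conventional value is valid (Cragg and Donald 1993; Guggenberger, Kleibergen, Mavroeidis and Chen 2012). Guggenberger, Kleibergen and Mavroeidis (2019, 2024) and Hoekstra and Windmeijer (2026) refine it under exact or approximate Kronecker structure.
* **General covariance.** Lee (2015), an unpublished paper that I know through later accounts, showed that the conventional value can fail. Chen and Fang (2019) gave a $2\times2$ counterexample for the related Kleibergen–Paap statistic. In contrast, Inoue, Jordà and Kuersteiner (2025) state that the conventional value is uniformly valid under general heteroskedasticity and dependence.
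* **Two-step tests.** Valid tests for general covariance are given by Chaudhuri and Zivot (2011) and D. Andrews (2017). Guggenberger et al. (2024) switch between the latter and a Kronecker test by model selection.

To my knowledge, the worst-case law of $J$ has not been determined. I claim no novelty for the bare fact of over-rejection under general covariance.

## 2. New results

Throughout, $Z$ is a standard normal vector, $x^\pm=\max(\pm x,0)$, and $\preceq$ denotes stochastic order. Fix $\alpha\in(0,1)$ and let $\chi^2_\nu(\alpha)$ be the upper $\alpha$-quantile of $\chi^2_\nu$.

If $k$ is $2^{4a+b}$ times an odd number, with $0\le b\le3$, its Radon–Hurwitz number is $\rho(k)=8a+2^b$. Call $(k,p,r)$ **exceptional** if
$$r\in\{1,p-1\}\quad\text{and}\quad p\le\rho(k).$$
Let $\Lambda\sim\chi^2_N$ in the exceptional case. Otherwise let $\Lambda$ have the mixture law $\frac12\chi^2_{N-1}+\frac12\chi^2_N$.

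**Theorem 1 (the least favorable law).** For all $k\ge p>r\ge1$ and all $c>0$,
$$\sup_{M\in V,\ \Sigma>0}P(J>c)=P(\Lambda>c).$$

Thus, for the subvector Anderson–Rubin statistic, projection gives the smallest valid constant critical value if and only if $m<\rho(k)$. With one nuisance coefficient, this means that $k$ is even. In every other case exactly half a degree of freedom can be saved, in the sense of the mixture, however large $m$ is. The conventional 5% test has the following size.

| $(k,m)$ | (2,1) | (3,1) | (3,2) | (4,1) | (4,2) | (4,3) |
|---|---|---|---|---|---|---|
| size | .147 | .081 | .213 | .099 | .200 | .428 |

Clustered data can produce any $\Sigma$. Independent observations with instruments $z$ and conditionally heteroskedastic errors $v$ produce $\Sigma=E[vv'\otimes zz']$. Accordingly, let $\mathcal H$ be the class of positive definite matrices of the form $\sum_i v_iv_i'\otimes z_iz_i'$, with $v_i\in\mathbb R^p$ and $z_i\in\mathbb R^k$. For $Z\in\mathbb R^k$ put
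$$Q_k=|Z|^2-\max(Z_1^+,Z_2^+)^2 .$$

**Theorem 2 (independent heteroskedastic data).** Let $r=m=p-1$, and let $(M,\Sigma)$ range over $V\times\mathcal H$.

(a) Always $J\preceq Q_k$.

(b) Let $m=1$, and let $c_k$ be the smallest $c$ with $\sup P(J>c)\le\alpha$. As $k\to\infty$, both $c_k$ and the upper $\alpha$-quantile of $Q_k$ equal
$$\chi^2_{k-1}(\alpha)+\frac14-\frac1{2\pi}+o(1).$$
In particular, the conventional test over-rejects for all large $k$.

(c) If $m/\sqrt k\to\infty$, then $\sup P\big(J>\chi^2_{k-m}(\alpha)\big)\to1$.

For $k=2$, part (a) gives the valid 5% critical value 4.25. The conventional value is 3.84 and the projection value is 5.99.

Section 6 realizes all the lower bounds in linear IV models with i.i.d. clusters or observations. Theorems 1 and 2 therefore contradict the conclusion of Inoue et al. (2025). That section also proves Theorem 3, on the bootstrap.

**Method.** Hill (2021) handles weak identification in a nonlinear specification test in three steps. He freezes the parameters that cannot be estimated, bootstraps a representation specific to each case, and takes the least favorable case compatible with the data. The last step builds on D. Andrews and Cheng (2012).

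We apply this scheme with the null space of $M$ as the frozen parameter. The case-specific representation comes from the conditioning argument of Moreira (2003), Kleibergen (2005) and I. Andrews and Mikusheva (2016b). Each case is then bounded by the distance from a Gaussian vector to an algebraic set through the origin, and the least favorable such set can be found exactly.

## 3. Freezing the null space

For a $q$-dimensional subspace $K\subset\mathbb R^p$, let
$$L_K=\{Y:Ya=0\text{ for all }a\in K\}.$$
Then $\dim L_K=kr$ and $V=\bigcup_KL_K$. Let $U_K$ be the orthogonal complement of $L_K$ for $\|\cdot\|_\Sigma$. It has dimension $N$. For $T\in L_K$ define the **slice**
$$C_K(T)=\{s\in U_K:T+s\in V\}.$$
It is closed and contains $0$. If $S$ is standard Gaussian in $(U_K,\|\cdot\|_\Sigma)$, then
$$J(T+S)\le\operatorname{dist}^2(S,C_K(T))\le\|S\|_\Sigma^2\sim\chi^2_N. \tag{1}$$

Call a random variable $G$ a **frozen bound** for $\Sigma$ if $J(T+S)\preceq G$ for every $K$ and every fixed $T\in L_K$.

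A frozen bound implies $J(X)\preceq G$ under the null. Indeed, choose $K\subset\ker M$ and split $X=T+S$ along $L_K\oplus U_K$. Then $S$ is standard Gaussian and independent of $T$, so we may condition on $T$.

For example, $\chi^2_d$ is a frozen bound for Kronecker $\Sigma$. After changes of basis, $\Sigma=I$ and $T+S=(T_1,S_2)$, where $T_1$ has $r$ columns. Projecting the $q$ columns of $S_2$ onto an $r$-dimensional space containing the columns of $T_1$ leaves a $\chi^2_d$ squared residual. This recovers the known result.

The next two lemmas supply our upper and lower bounds.

**Lemma 1.** Let $C\subset\mathbb R^N$ be closed, with $N\ge2$ and $0\in C$.

(i) If $C$ contains a point of every norm, then $\operatorname{dist}^2(Z,C)\preceq|Z|^2-(Z_1^+)^2$. The right side has law $\frac12\chi^2_{N-1}+\frac12\chi^2_N$.

(ii) If, for every $t>0$, $C$ contains two points of norm $t$ with nonpositive inner product, then $\operatorname{dist}^2(Z,C)\preceq Q_N$.

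*Proof.* Fix $c>0$ and condition on $|Z|$. If $|Z|^2\le c$, all the variables being compared are at most $c$. Otherwise put $t=(|Z|^2-c)^{1/2}$. For a unit vector $u$,
$$|Z-tu|^2\le c\iff\langle Z,u\rangle\ge t .$$

In case (i), the event $\{\operatorname{dist}^2(Z,C)\le c\}$ therefore contains a spherical cap congruent to $\{Z_1\ge t\}=\{|Z|^2-(Z_1^+)^2\le c\}$.

In case (ii), it contains two such caps whose centers make an angle of at least $\pi/2$. The event $\{Q_N\le c\}$ is the union of two such caps at angle exactly $\pi/2$. It remains to see that the measure of the union is nondecreasing in the angle. Condition further on the length of the projection of $Z$ onto a plane containing both centers. The caps become two arcs of equal length, less than $\pi$, on a circle with uniform measure. Their overlap is nonincreasing in the angle. ∎

**Lemma 2.** Let $M\in V$, let $B_1,\dots,B_\nu$ be $k\times p$ matrices, and put
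$$C=\Big\{s\in\mathbb R^\nu:M+\sum_i s_iB_i\in V\Big\},\qquad 
\Sigma_\epsilon=\sum_i\operatorname{vec}B_i(\operatorname{vec}B_i)'+\epsilon^2I .$$
Then, for every $c$,
$$\liminf_{\epsilon\downarrow0}P_{M,\Sigma_\epsilon}(J>c)\ge P(\operatorname{dist}^2(Z,C)>c).$$
If every $B_i$ has rank one, then $\Sigma_\epsilon\in\mathcal H$.

*Proof.* Write $Bs=\sum s_iB_i$ and $X=M+BZ+\epsilon\tilde Z$, where $\tilde Z$ is an independent standard normal matrix. We have
$$\|Y\|^2_{\Sigma_\epsilon}=\min\{|x|^2+|\tilde x|^2:Bx+\epsilon\tilde x=Y\},$$
and hence
$$J=\min\{|Z-s|^2+|\tilde Z-\tilde s|^2:M+Bs+\epsilon\tilde s\in V\}.$$
The pair $(0,0)$ is feasible, so minimizers stay bounded as $\epsilon\downarrow0$. Since $V$ is closed, each limit point has $s\in C$. Thus $\liminf J\ge\operatorname{dist}^2(Z,C)$ pointwise, and Fatou's lemma gives the inequality.

For the last assertion, $\operatorname{vec}(zv')=v\otimes z$, and $I$ is the sum of the terms given by the matrix units. ∎

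## 4. Proof of Theorem 1

Call an $N$-dimensional subspace $U\subset\mathbb R^{k\times p}$ **avoiding** if $U\cap V=\{0\}$.

**Lemma 3.** If $U_K$ is not avoiding, then every slice $C_K(T)$ contains a point of every norm.

*Proof.* Some nonzero element of $U_K$ vanishes on a $q$-dimensional space $K_1$. Since $q<p$, there is a continuous path $A_\tau$, $0\le\tau\le1$, of $p\times q$ matrices with orthonormal columns, such that $A_0$ spans $K$ and $A_1$ spans $K_1$. Consider the maps
$$\Phi_\tau:U_K\to\mathbb R^{k\times q},\qquad s\mapsto sA_\tau,$$
between spaces of dimension $N$. The map $\Phi_0$ is invertible and $\Phi_1$ is not. Let $\tau_*>0$ be the first time at which $\Phi_\tau$ is singular.

For $\tau<\tau_*$ put $s(\tau)=-\Phi_\tau^{-1}(TA_\tau)$. Then $(T+s(\tau))A_\tau=0$, so $s(\cdot)$ is a continuous curve in the slice, with $s(0)=0$. If the curve is unbounded, we are done.

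Otherwise it has a limit point $s_*$ as $\tau\uparrow\tau_*$, and $(T+s_*)A_{\tau_*}=0$. The slice then contains $s_*+\ker\Phi_{\tau_*}$, which includes a line through $s_*$. The curve supplies all norms below $\|s_*\|_\Sigma$, and the line supplies the rest. ∎

In coding theory, an avoiding subspace is called a real maximum rank distance code; see Neri and Zullo (2026). We use the theorem of Hurwitz, Radon and Adams:

> The largest dimension of a linear space of real $k\times k$ matrices whose nonzero members are all invertible is $\rho(k)$ (Adams 1962; Adams, Lax and Phillips 1965).

**Lemma 4.** An avoiding subspace exists if and only if $(k,p,r)$ is exceptional.

*Proof. Case $r=p-1$.* An avoiding $U$ has dimension $k$, and $s\mapsto sa$ is an isomorphism $U\to\mathbb R^k$ for each $a\ne0$. These maps form a $p$-dimensional space whose nonzero members are invertible. Conversely, given such a space $\{B(a):a\in\mathbb R^p\}$, the matrices of the maps $a\mapsto B(a)x$, for $x\in\mathbb R^k$, form an avoiding subspace. So the condition is $p\le\rho(k)$.

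*Case $r=1$.* For any $r$, a subspace is avoiding exactly when it is complementary to every $L_K$ with $\dim K=p-r$. The Frobenius orthogonal complement of $L_K$ is $L_{K^\perp}$. Taking Frobenius complements therefore exchanges the avoiding subspaces for ranks $r$ and $p-r$. This reduces $r=1$ to the previous case.

*Case $2\le r\le p-2$.* Suppose $U$ is avoiding. Write $\mathbb R^p=\mathbb R^4\oplus\mathbb R^{q-2}\oplus\mathbb R^{r-2}$. Let $\mathcal E$ be the tautological bundle over the Grassmannian of oriented planes $E\subset\mathbb R^4$.

For each $E$, restriction is an isomorphism $U\to\operatorname{Hom}(E\oplus\mathbb R^{q-2},\mathbb R^k)$. Hence $\mathcal E^{\oplus k}$ is stably trivial, and its rational Pontryagin class $k\,p_1(\mathcal E)$ vanishes.

But this Grassmannian is the smooth quadric surface in $\mathbb{CP}^3$, and $\mathcal E$ is the real bundle underlying $\mathcal O(-1)$. So $p_1(\mathcal E)=c_1(\mathcal O(-1))^2$, which integrates to the degree of the quadric, namely 2. This is a contradiction. ∎

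**The exceptional case.** By (1), $\chi^2_N$ is a frozen bound. For the lower bound, apply Lemma 2 with $M=0$ and with $B_1,\dots,B_N$ a basis of an avoiding subspace. Then $C=\{0\}$, so $\operatorname{dist}^2(Z,C)\sim\chi^2_N$.

The simplest instance, which has the same shape as Chen and Fang's example, is
$$X=\begin{pmatrix}Z_1&-Z_2\\Z_2&Z_1\end{pmatrix}+\epsilon\tilde Z,\qquad J\to Z_1^2+Z_2^2 .$$

**The other cases: upper bound.** By Lemma 4, no $U_K$ is avoiding. Lemma 3, Lemma 1(i) and (1) show that $\Lambda$ is a frozen bound for every $\Sigma$.

**The other cases: lower bound.** We construct sets $C$ that collapse onto a ray. Since $k-r\ge q$, we can form the $(k-r)\times q$ matrix $\iota=(I_q,0)'$. Extend $\ell_1(D)=\operatorname{tr}(\iota'D)$ to a basis $\ell_1,\dots,\ell_d$ of the linear forms on $\mathbb R^{(k-r)\times q}$. For $\delta>0$ and $w\in\mathbb R^d$, define $D_\delta(w)$ as the matrix $D$ satisfying
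$$\ell_1(D)=w_1,\qquad \delta\,\ell_j(D)=w_j\quad(j\ge2).$$

Let $s=(F,w)\in\mathbb R^{r\times q}\times\mathbb R^d=\mathbb R^N$. Apply Lemma 2 to the affine family
$$M+Bs=\begin{pmatrix}I_r&F\\ \delta^{-1}\iota F'&D_\delta(w)\end{pmatrix}. \tag{2}$$
By the Schur complement, this matrix lies in $V$ exactly when $D_\delta(w)=\delta^{-1}\iota F'F$. On the resulting set $C_\delta$, using Frobenius norms,
$$w_1=|F|^2/\delta\ge|D_\delta(w)| .$$
It follows that
$$w_1\ge0,\qquad |F|^2=\delta w_1,\qquad |w_j|\le\delta\|\ell_j\|w_1\quad(j\ge2).$$

So bounded sequences of points of $C_\delta$, with $\delta\downarrow0$, accumulate only on the nonnegative $w_1$-axis. A nearest point of $C_\delta$ to $Z$ has norm at most $2|Z|$. Listing the coordinate $w_1$ first, we obtain
$$\liminf_{\delta\downarrow0}\operatorname{dist}^2(Z,C_\delta)\ge|Z|^2-(Z_1^+)^2 .$$
Lemma 2 and Fatou's lemma complete the proof. ∎

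## 5. Proof of Theorem 2

### Part (a)

We show that $Q_k$ is a frozen bound for every $\Sigma\in\mathcal H$.

Changes of basis in $\mathbb R^k$ and $\mathbb R^p$ preserve $J$ and $\mathcal H$. We may therefore assume that $K=\operatorname{span}(e_1)$ and $\operatorname{Var}(Xe_1)=I$. Put
$$A_j=\operatorname{Cov}(Xe_j,Xe_1)=\sum_i(v_i'e_j)(v_i'e_1)\,z_iz_i'.$$
These matrices are symmetric. The space $U_K$ consists of the matrices $(x,A_2x,\dots,A_px)$, and such a matrix has $\Sigma$-norm $|x|$.

Write $A=A_2$ and $b=Te_2$. The first two columns of $T+s$ are $x$ and $b+Ax$. Thus the slice contains every $x$ for which these two vectors are linearly dependent.

Use an orthonormal eigenbasis of $A$, with eigenvalues $\lambda_j$, and suppose first that every $b_j\ne0$. The point $x(u)=(uI-A)^{-1}b$ satisfies $b+Ax=ux$, so it lies in the slice. Its norm takes every positive value on $u>\lambda_{\max}$, and again on $u<\lambda_{\min}$. For $u>\lambda_{\max}$ and $u'<\lambda_{\min}$,
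$$\langle x(u),x(u')\rangle=\sum_j\frac{b_j^2}{(u-\lambda_j)(u'-\lambda_j)}<0 .$$
This verifies the hypothesis of Lemma 1(ii).

For general $b$, fix $t$, approximate $b$ by vectors with nonzero coordinates, and take a convergent subsequence of the resulting pairs of norm $t$. Linear dependence and the nonpositive inner product survive the limit. Now apply Lemma 1(ii) and (1). ∎

### Part (b)

**Step 1: a quantile expansion.** Let $j$ be fixed, and let $Y$ have a fixed integrable law and be independent of $\chi^2_{k-j}$. We claim that the upper $\alpha$-quantile of $\chi^2_{k-j}+Y$ is
$$\chi^2_k(\alpha)+EY-j+o(1). \tag{3}$$

Let $F_\nu$ and $f_\nu$ be the distribution function and density of $\chi^2_\nu$, and put $b_\nu=\chi^2_\nu(\alpha)$. By Stirling's formula, $\sqrt{2\nu}f_\nu$ is uniformly bounded for $\nu\ge2$. Also, $\sqrt{2\nu}f_\nu(b_\nu+x)$ converges, locally uniformly in $x$, to a constant $\phi_\alpha>0$. Dominated convergence gives, for each $t$,
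$$\sqrt{2\nu}\,E[F_\nu(b_\nu+t-Y)-F_\nu(b_\nu)]\to\phi_\alpha(t-EY).$$
So the quantile of $\chi^2_\nu+Y$ is $b_\nu+EY+o(1)$. Comparing with the case $Y\sim\chi^2_j$ proves (3).

Splitting by the signs of $Z_1,Z_2$, and using $E\max(Z_1^2,Z_2^2)=1+2/\pi$, gives
$$\kappa:=E\max(Z_1^+,Z_2^+)^2=\frac34+\frac1{2\pi}.$$
By (3), the quantile of $Q_k$ is
$$\chi^2_k(\alpha)-\kappa+o(1)=\chi^2_{k-1}(\alpha)+1-\kappa+o(1).$$
By part (a), this bounds $c_k$ from above.

**Step 2: a curve that imitates two perpendicular rays.** Fix an integer $h\ge2$ and put
$$\ell=h^5,\qquad \tau_0=\tau_\ell=h^4,\qquad \tau_j=h\quad(0<j<\ell).$$
For $k>\ell$, let $M+Bs$ be the $k\times2$ matrix with rows
$$(s_j,\ \tau_j+js_j)\quad(0\le j\le\ell),\qquad (s_j,\ 0)\quad(\ell<j<k).$$
Each coordinate of $s$ multiplies a matrix of rank one.

A null vector $(1,0)'$ forces $s=0$. A null vector $(u,-1)'$ forces $(u-j)s_j=\tau_j$ for $j\le\ell$. In that case $u\notin\{0,\dots,\ell\}$, and so $s_j=0$ for $j>\ell$. The set in Lemma 2 is therefore $C_h\times\{0\}$, where $C_h\subset\mathbb R^{\ell+1}$ consists of $0$ and the points
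$$s(u)=\Big(\frac{\tau_j}{u-j}\Big)_{j=0}^{\ell}.$$

For $Z=(Z_0,\dots,Z_\ell)$ put
$$D_h=|Z|^2-\operatorname{dist}^2(Z,C_h)=\sup_{s\in C_h}\big(2\langle Z,s\rangle-|s|^2\big).$$
Lemma 2 and (3) give $c_k\ge\chi^2_k(\alpha)-ED_h+o(1)$ for each fixed $h$. It remains to prove that $\limsup_{h\to\infty}ED_h\le\kappa$.

**Step 3: the range $-h^3\le u\le\ell+h^3$.** Here some coordinate of $s=s(u)$ has modulus at least $h$, so $|s|\ge h$.

Let $j_*$ be an index in $\{1,\dots,\ell-1\}$ nearest to $u$. Every other such index satisfies $|u-j|\ge|j-j_*|-\frac12$. Treating the coordinates $0$, $j_*$ and $\ell$ separately gives
$$\|s\|_1\le3|s|+2h\sum_{i=1}^{\ell}\frac1{i-1/2}\le C_0(\log h)|s|,$$
where $C_0$ is an absolute constant. With $\Theta=C_0(\log h)\|Z\|_\infty$, it follows that
$$2\langle Z,s\rangle-|s|^2\le2\Theta|s|-|s|^2\le\Theta^2\mathbf 1\{2\Theta>h\}\le4\Theta^4/h^2 .$$
The last expression does not depend on $u$. Its mean is $O(h^{-2}\log^6h)$, which tends to zero.

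**Step 4: the outer ranges.** For $u=-x$ with $x>h^3$, we have $s_0<0$ and $|s_\ell|\le1/h$. Hence
$$2\langle Z,s\rangle-|s|^2\le(Z_0^-)^2+\frac{2|Z_\ell|}{h}+2|R(x)|,\qquad R(x)=h\sum_{j=1}^{\ell-1}\frac{Z_j}{x+j}.$$
Since $R(\infty)=0$ and $\operatorname{Var}R'(x)\le h^2x^{-3}$,
$$E\sup_{x\ge h^3}|R(x)|\le\int_{h^3}^\infty hx^{-3/2}\,dx=2h^{-1/2}.$$
The range $u>\ell+h^3$ is symmetric, with leading term $(Z_\ell^+)^2$.

Combining the three ranges gives $ED_h\le E\max(Z_0^-,Z_\ell^+)^2+o(1)=\kappa+o(1)$. ∎

### Part (c)

For $\mu>0$ let $g(x)=\log\max(|1+x/\mu|,\frac12)$. This function is $(2/\mu)$-Lipschitz. For an absolute constant $C_1$ and all real $y$,
$$\big|\log\max(|1+y|,\tfrac12)-y+y^2/2\big|\le C_1|y|^3 .$$
Thus $Eg(Z_1)=-1/(2\mu^2)+O(\mu^{-3})$. Fix $\mu$ so large that $Eg(Z_1)=-b<0$.

Define $M+Bs$ as follows, with all unlisted entries zero.

* Row $i\le p$ has $\mu+s_i$ in column $i$, and $-\mu$ in column $i+1$ modulo $p$.
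* Row $i>p$ has $s_i$ in column 1.

Then $M$ annihilates $(1,\dots,1)'$, and every $B_i$ has rank one.

A nonzero null vector $a$ satisfies $(\mu+s_i)a_i=\mu a_{i+1}$ cyclically. One zero coordinate would force $a=0$, so all its coordinates are nonzero. Every $s\in C$ therefore satisfies
$$\prod_{i\le p}(1+s_i/\mu)=1,\qquad s_i=0\quad(i>p).$$
In particular, $\sum_{i\le p}g(s_i)\ge0$.

With probability tending to one, $\sum_{i\le p}g(Z_i)\le-bp/2$. On this event, the Lipschitz bound and Cauchy–Schwarz give
$$\operatorname{dist}^2(Z,C)\ge\frac{\mu^2b^2}{16}\,p+\sum_{i>p}Z_i^2 .$$
The last sum is $k-p+O_P(\sqrt k)$, while $\chi^2_{k-m}(\alpha)=k-p+O(\sqrt k)$. Since $p/\sqrt k\to\infty$, Lemma 2 proves the claim. ∎

## 6. Sampling models and an adaptive bootstrap

### The lower bounds occur in linear IV models

Let $M\in V$ and $\Sigma>0$. Write
$$\Sigma=\sum_{i=1}^L\operatorname{vec}B_i(\operatorname{vec}B_i)',\qquad B_i=\sum_{t=1}^gz_{it}v_{it}' .$$
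Generate $n$ independent clusters of size $g$. Each cluster draws a uniform index $I\in\{1,\dots,L\}$ and an independent $\xi\sim N(0,1)$. Its $t$-th observation has instruments $z_{It}$ and endogenous variables
$$w_t=n^{-1/2}M'\Gamma^{-1}z_{It}+\sqrt L\,\xi\,v_{It},\qquad \Gamma=E\sum_tz_{It}z_{It}' .$$
The matrix $\Gamma$ is invertible because $\Sigma>0$.

If $Ma=0$, then $w_t'a$ has mean zero given the instruments. After a change of basis, $a=(1,-\gamma')'$, so this is a correctly specified IV model.

The matrix $n^{-1/2}\sum zw'$ converges in law to $N(M,\Sigma)$, and the usual cluster-robust covariance estimator converges to $\Sigma$. Hence the feasible statistic converges in law to $J$. Restricting the range of $\gamma$ in the minimization can only increase it.

One can take $g=p$ for any $\Sigma$, and $g=1$ for $\Sigma\in\mathcal H$. When $r=p-1$, the family (2) needs only $g=2$. So clusters of two observations already produce the mixture law in the limit.

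### The bootstrap test

Fix the dimensions. Suppose we observe $X_n$ and $\hat\Sigma_n$. Assume that there are deterministic $M_n$, $\Sigma_n>0$ and $\eta_n\downarrow0$, and a coupling with standard normal vectors $Z_n$, such that
$$\big|\Sigma_n^{-1/2}\operatorname{vec}(X_n-M_n)-Z_n\big|+\big\|\Sigma_n^{-1/2}\hat\Sigma_n\Sigma_n^{-1/2}-I\big\|=o_P(\eta_n). \tag{A}$$
For normalized sums of i.i.d. observations or clusters with bounded standardized fourth moments, and the sample covariance, (A) holds with $\eta_n=1/\log n$. This follows from Yurinskii's coupling and Chebyshev's inequality. The sequences $M_n$ and $\Sigma_n$ are arbitrary, so the size statements below are uniform.

Let $\hat\delta$ denote distance to $V$, and $\hat P_K$ orthogonal projection onto $L_K$, both in the norm given by $\hat\Sigma_n$. Put $\hat J=\hat\delta(X_n)^2$. The test has four steps.

1. Draw $E^*\sim N(0,\hat\Sigma_n)$, for example by a wild bootstrap with Gaussian multipliers.
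2. For each $K$, let $\hat d_K$ be the conditional upper $\alpha$-quantile of $\hat\delta\big(\hat P_KX_n+(I-\hat P_K)E^*\big)$.
3. Retain the set $\hat{\mathcal K}=\{K:\|X_n-\hat P_KX_n\|^2_{\hat\Sigma_n}\le\log n\}$.
4. Reject if $\hat J>\hat c$, where $\hat c=\big(\eta_n+\sup_{K\in\hat{\mathcal K}}\hat d_K\big)^2$ and $\sup\emptyset=0$.

Step 3 is the device of Berger and Boos (1994). It plays the role of Hill's identification-category selection.

**Theorem 3.** Assume (A). Let $G=\Lambda$. Alternatively, let $G=Q_k$ if $r=p-1$ and every $\Sigma_n\in\mathcal H$, or $G\sim\chi^2_d$ if every $\Sigma_n$ is Kronecker. Let $c_G$ be the upper $\alpha$-quantile of $G$.

(a) If $M_n\in V$, then $\limsup P(\hat J>\hat c)\le\alpha$. Also, $\limsup P(\hat J>c)\le P(G>c)$ for each $c>0$.

(b) For any sequence $M_n$, $\hat c\le c_G+o_P(1)$.

(c) If $M_n=\sqrt n\,\Pi+O(1)$ with $\operatorname{rank}\Pi=r$, and $\Sigma_n\to\Sigma>0$, then $\hat c\to\chi^2_d(\alpha)$ in probability.

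The same test thus attains all three bounds, with no pretest of the covariance structure. Part (a) and the models above also show that Theorem 1 gives the exact asymptotic size of feasible tests with constant critical values.

*Proof.* Apply $\Sigma_n^{-1/2}$ to the whole space, so that $\Sigma_n=I$, and let $\delta$ be Euclidean distance to the image of $V$. Write $E^*=\hat\Sigma_n^{1/2}Z^*$ with $Z^*$ an independent standard normal vector.

The function $\delta$ is 1-Lipschitz, and $\delta(T+e)\le|e|$ for $T\in V$. By (A), uniformly in $Y$ and $K$,
$$|\hat\delta(Y)-\delta(Y)|\le o_P(\eta_n)\,\delta(Y),\qquad\|\hat P_K-P_K\|=o_P(\eta_n), \tag{4}$$
where $P_K$ is the Euclidean projection. The second bound follows from $\hat P_K=O(O'\hat\Sigma_n^{-1}O)^{-1}O'\hat\Sigma_n^{-1}$, where $O$ is an orthonormal basis matrix for $L_K$.

(a) Choose $K\subset\ker M_n$. Then $K\in\hat{\mathcal K}$ with probability tending to one, and
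$$\hat J^{1/2}=\delta(M_n+Z_n)+o_P(\eta_n).$$
Since $G$ is a frozen bound with a continuous law, this proves the assertion about constant $c$.

By (A) and (4), the bootstrap variable for this $K$ differs from
$$\delta^*=\delta\big(M_n+P_KZ_n+(I-P_K)Z^*\big)$$
by at most $\epsilon_n(1+|Z^*|)$, where $\epsilon_n=o_P(\eta_n)$ does not depend on $Z^*$.

Fix $\zeta\in(0,1-\alpha)$ and choose $R$ with $P(|Z^*|>R)\le\zeta$. Let $d_n$ be the upper $(\alpha+\zeta)$-quantile of $\delta^*$ given $P_KZ_n$. Then $\hat d_K\ge d_n-\epsilon_n(1+R)$.

Outside an event of vanishing probability, rejection therefore implies $\delta(M_n+Z_n)>d_n$. Given $P_KZ_n$, the variables $\delta(M_n+Z_n)$ and $\delta^*$ have the same law. So this event has probability at most $\alpha+\zeta$. Let $\zeta\downarrow0$.

(b) Put $T=\hat P_KX_n\in L_K$. By (4), uniformly in $K$, the bootstrap variable is at most
$$\delta\big(T+(I-P_K)Z^*\big)+o_P(1)|Z^*| .$$
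The frozen bound applies to the square of the first term for every $K$ and $T$. Truncating $|Z^*|$ as in (a), and using continuity of the quantiles of $G$, proves the claim.

(c) With probability tending to one, $\hat{\mathcal K}$ contains $\ker\Pi$. Uniformly over $K\in\hat{\mathcal K}$, the point $T=\hat P_KX_n\in V$ satisfies $T/\sqrt n\to\Pi$ in probability.

Near $\Pi$, the cone $V$ is a smooth manifold of codimension $d$. Hence, uniformly over these $K$ and bounded $s$, $\hat\delta(T+s)$ differs by $o_P(1)$ from the $\hat\Sigma_n$-distance of $s$ to the tangent space of $V$ at $T$.

That tangent space contains $L_K$. So the squared distance to it from $(I-\hat P_K)E^*$ equals the squared distance from $E^*$, which is exactly $\chi^2_d$. Thus $\hat d_K^2\to\chi^2_d(\alpha)$ in probability, uniformly over $\hat{\mathcal K}$. ∎

## 7. What remains open

Theorem 1 settles the problem for unrestricted covariance in all dimensions. Within $\mathcal H$, the bound $Q_k$ is valid for all $k$ and $m$, but I have proved it sharp only for $m=1$ as $k\to\infty$. The exact least favorable law in $\mathcal H$ for fixed $k$, or for $m\ge2$, is not determined here.

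## References

Adams, J. F. (1962). Vector fields on spheres. *Ann. of Math.* 75.

Adams, J. F., Lax, P. D. and Phillips, R. S. (1965). On matrices whose real linear combinations are nonsingular. *Proc. Amer. Math. Soc.* 16.

Andrews, D. W. K. (2017). Identification-robust subvector inference. Cowles Foundation Discussion Paper 2105.

Andrews, D. W. K. and Cheng, X. (2012). Estimation and inference with weak, semi-strong, and strong identification. *Econometrica* 80.

Andrews, I. and Mikusheva, A. (2016a). A geometric approach to nonlinear econometric models. *Econometrica* 84.

Andrews, I. and Mikusheva, A. (2016b). Conditional inference with a functional nuisance parameter. *Econometrica* 84.

Berger, R. L. and Boos, D. D. (1994). P values maximized over a confidence set for the nuisance parameter. *J. Amer. Statist. Assoc.* 89.

Chaudhuri, S. and Zivot, E. (2011). A new method of projection-based inference in GMM with weakly identified nuisance parameters. *J. Econometrics* 164.

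Chen, Q. and Fang, Z. (2019). Improved inference on the rank of a matrix. *Quantitative Economics* 10.

Cragg, J. G. and Donald, S. G. (1993). Testing identifiability and specification in instrumental variable models. *Econometric Theory* 9.

Cragg, J. G. and Donald, S. G. (1997). Inferring the rank of a matrix. *J. Econometrics* 76.

Dufour, J.-M. and Taamouti, M. (2005). Projection-based statistical inference in linear structural models with possibly weak instruments. *Econometrica* 73.

Guggenberger, P., Kleibergen, F., Mavroeidis, S. and Chen, L. (2012). On the asymptotic sizes of subset Anderson–Rubin and Lagrange multiplier tests in linear instrumental variables regression. *Econometrica* 80.

Guggenberger, P., Kleibergen, F. and Mavroeidis, S. (2019). A more powerful subvector Anderson Rubin test in linear instrumental variables regression. *Quantitative Economics* 10.

Guggenberger, P., Kleibergen, F. and Mavroeidis, S. (2024). A powerful subvector Anderson–Rubin test in linear instrumental variables regression with conditional heteroskedasticity. *Econometric Theory* 40.

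Hill, J. B. (2021). Weak-identification robust wild bootstrap applied to a consistent model specification test. *Econometric Theory* 37. First posted on arXiv in 2018.

Hoekstra, J. and Windmeijer, F. (2026). Best feasible conditional critical values for a more powerful subvector Anderson–Rubin test. arXiv:2601.17843.

Inoue, A., Jordà, Ò. and Kuersteiner, G. M. (2025). Uniform validity of the subset Anderson–Rubin test under heteroskedasticity and nonlinearity. arXiv:2507.01167.

Kleibergen, F. (2005). Testing parameters in GMM without assuming that they are identified. *Econometrica* 73.

Lee, J. (2015). Asymptotic sizes of subset Anderson–Rubin tests with weakly identified nuisance parameters and general covariance structure. Unpublished manuscript.

Moreira, M. J. (2003). A conditional likelihood ratio test for structural models. *Econometrica* 71.

Neri, A. and Zullo, F. (2026). Rank-metric codes over arbitrary fields: bounds and constructions. arXiv:2601.15464.

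Stock, J. H. and Wright, J. H. (2000). GMM with weak identification. *Econometrica* 68.
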